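\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}
\usepackage{geometry}
\usepackage{hyperref}

\title{Sparse cancellation and free subalgebras of Burnside group $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}

\begin{document}

\maketitle

\begin{abstract}
Let $B(m,n)$ be the free Burnside group of rank $m\geq 2$ and odd exponent $n\geq 665$. We prove that $C^*_r(B(m,n))$ contains $C^*_r(\FF_2)$, and that the group factor $L(B(m,n))$ contains $L(\FF_2)$. This gives a positive answer to the operator algebraic von Neumann problem for these torsion groups, both for $C^*$-algebras and for von Neumann algebras.

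The result follows from a general criterion. If a group has many generators, and any two vertices of its Cayley graph are joined by few trails, then two explicit elements of the group ring generate a copy of Voiculescu's semicircular $C^*$-algebra. This copy is the range of a conditional expectation.
\end{abstract}

\section{Introduction}

A group containing the free group $\FF_2$ is nonamenable. Von Neumann's problem asked for the converse. It was answered in the negative by Ol'shanskii \cite{Ol80}, and Adian \cite{Adi82} then showed that the free Burnside groups $B(m,n)$ of odd exponent $n\geq 665$ are counterexamples. The operator algebraic version of the problem asks whether the missing free group can be found in the algebra: for a nonamenable group $G$, does $L(G)$ contain $L(\FF_2)$, and does $C^*_r(G)$ contain $C^*_r(\FF_2)$?

The main positive result is due to Gaboriau and Lyons \cite{GL09}. They found the orbits of a free $\FF_2$-action inside a Bernoulli shift of any nonamenable group $\Lambda$, and deduced that $L(\FF_2)\subseteq L(H\wr\Lambda)$ for every infinite group $H$; see \cite{BHI18} for an extension to equivalence relations. Their construction is measurable, and it draws its randomness from the base of the wreath product. It does not apply to $B(m,n)$, whose abelian subgroups are finite \cite{Adi79}. For reduced $C^*$-algebras, we know of no earlier positive answer for any group without free subgroups.

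For large exponents, $C^*_r(B(m,n))$ is simple \cite{OO14}, and it was recently shown to be selfless \cite{Cas26}. Selflessness \cite{Rob25} places $C^*_r(\FF_2)$ in the ultrapower, but not in the algebra itself. For instance, the Jiang--Su algebra is selfless and contains no unital copy of $C^*_r(\FF_2)$.

In this paper, we answer both questions for free Burnside groups. We do not settle them for arbitrary nonamenable groups.

\vspace{.2in}

Throughout, $\tau$ denotes the canonical trace of a group algebra. We write $\cS$ for the $C^*$-algebra generated by two free semicircular elements, with its canonical trace. Its weak closure is $L(\FF_2)$, and it contains two free Haar unitaries \cite{VDN92}. Hence $C^*_r(\FF_2)\subseteq\cS$.

Let $G$ be generated by $g_1,\dots,g_N$, where the $2N$ elements $g_j^{\pm1}$ are distinct. The Cayley graph has the edges $\{y,yg_j\}$. A \emph{trail} is a path that uses no edge twice, in either direction. It may revisit vertices, and it may be closed.

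\begin{dfn}\label{sparse}
Let $\beta>0$ and let $k\geq2$ be an integer. We call $(g_1,\dots,g_N)$ $(\beta,k)$-sparse if the Cayley graph has no cycle of length at most $k$ and, for all vertices $y,z$ and all $\ell\geq1$, there are at most $N^{\beta\ell}$ trails of length $\ell$ from $y$ to $z$.
\end{dfn}

For $k=2$ the condition on cycles is vacuous. Our first result says that sparseness forces exact freeness.

\begin{thm}\label{main 1}
Let $k\geq2$ and $0<\beta<\frac12-\frac1{2k}$. There is $N_0$ with the following property. Let $N\geq N_0$ be even, let $(g_1,\dots,g_N)$ be a $(\beta,k)$-sparse generating family of a group $G$, and put
\begin{align*}
x_1=\frac1{\sqrt N}\sum_{j\leq N/2}(g_j+g_j^{-1}),\qquad
x_2=\frac1{\sqrt N}\sum_{j>N/2}(g_j+g_j^{-1}).
\end{align*}
Then there is a trace preserving isomorphism $C^*(1,x_1,x_2)\cong\cS$, and there is a trace preserving conditional expectation from $C^*_r(G)$ onto $C^*(1,x_1,x_2)$.
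\end{thm}

Combining this with Adian's presentation of $B(m,n)$, we obtain the main theorem.

\begin{thm}\label{main 2}
Let $m\geq2$ and let $n\geq665$ be odd. There are two self-adjoint elements of $\CC[B(m,n)]$ which generate a copy of $\cS$ with a trace preserving conditional expectation. In particular, there are unital trace preserving embeddings
\begin{align*}
C^*_r(\FF_2)\hookrightarrow C^*_r(B(m,n)),\qquad L(\FF_2)\hookrightarrow L(B(m,n)).
\end{align*}
\end{thm}

\begin{ex}
For all sufficiently large odd $n$, Ol'shanskii and Sapir \cite{OS02} constructed a finitely presented group without free noncyclic subgroups which contains $B(2,n)$. By Theorem~\ref{main 2}, its reduced $C^*$-algebra contains $C^*_r(\FF_2)$.
\end{ex}

\vspace{.2in}

Our approach is loosely related to the mechanism of Toyota \cite[Section~2]{Toy26}. There, a unitary built from elements $h_j+h_j^{-1}$ is spread over many group elements. A non-cancellation lemma ensures that, up to a prescribed length, the only words contributing to an expectation are those that cancel for formal reasons. Our elements are also spread out, but our setting differs in two ways. In a torsion group the unwanted cancellations cannot be avoided, so we bound their number instead. An embedding also requires control of all lengths at once. We get this from a recursion for the Fourier coefficients, which becomes a contraction when the generators are spread thinly enough.

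The recursion is a signed version of the Simon--Lieb inequality \cite{Sim80}. We control it with classical correlation inequalities for the Ising model \cite{Fis67,Gin70,Aiz82}. The idea that an analytic perturbation of a semicircular system generates the same $C^*$-algebra is due to Guionnet and Shlyakhtenko \cite{GS14}, and transport along a flow appears in \cite{DGS21}. We prove the version that we need.

\section{Free subalgebras for sparse generating families}

This section contains the proof of Theorem~\ref{main 1}. The first subsection is analytic and assumes a certain system of weights. The second constructs these weights, and the third combines the two.

Fix an integer $N\geq 1$ and a group $H$ generated by a finite set $T=T_1\sqcup T_2$, where $e\notin T$, $T_i=T_i^{-1}$ and $|T_i|\leq2N$. For $s\in T_i$ put $i(s)=i$. Whenever $a,y\in H$ and $s\in T$ are given, we write
\begin{align*}
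z=z(a,y,s)=s^{-1}y^{-1}a,\qquad\text{so that } a=ysz.
\end{align*}
For $a\in T$, the symbol $\sum'$ denotes summation over all $(y,s)\in H\times T$ other than $(e,a)$.

\begin{dfn}\label{cuts}
A system of cuts consists of a function $\phi:H\to(0,\infty)$ with $\phi(e)=1$ and functions $d_a:H\times T\to\RR$, for $a\neq e$, such that
\begin{enumerate}[(C1)]
\item $\sum_{j=1}^\ell d_a(s_1\cdots s_{j-1},s_j)=1$ whenever $s_1,\dots,s_\ell\in T$ and $s_1\cdots s_\ell=a$;
\item $N^{-1/2}\sum_{y,s}|d_a(y,s)|\,\phi(y)\phi(z)\leq\frac1{50}\phi(a)$ for every $a\neq e$;
\item $\sum'|d_a(y,s)|\,\phi(y)\phi(z)\leq\frac1{100}$ for every $a\in T$.
\end{enumerate}
\end{dfn}

Note that (C1) gives $d_a(e,a)=1$ for $a\in T$.

\subsection{Analytic ingredient}

Assume that a system of cuts is given. Call $c\in\RR^T$ \emph{admissible} if
\begin{align*}
c_{s^{-1}}=c_s,\qquad |c_s|\leq N^{-1/2},\qquad \sum_{s\in T_i}c_s^2=1\quad(i=1,2).
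\end{align*}
For such $c$, let $x=(x_1,x_2)$ with $x_i=\sum_{s\in T_i}c_ss\in\CC H$. By (C2) and (C3),
\begin{align}
\sum_{y,s}|c_sd_a(y,s)|\,\phi(y)\phi(z)&\leq\tfrac1{50}\phi(a)\qquad(a\neq e),\label{small 1}\\
\sum_{a\in T_i}|c_a|\,{\sum}'|c_sd_a(y,s)|\,\phi(y)\phi(z)&\leq\tfrac1{50}\qquad(i=1,2).\label{small 2}
\end{align}

For a noncommutative polynomial $P\in\CC\langle X_1,X_2\rangle$ and $a\in H$, put $\tau_a(P)=\tau(a^{-1}P(x))$. For linear functionals $\alpha,\alpha'$ on $\CC\langle X_1,X_2\rangle$, define $\alpha*_i\alpha'$ on monomials by
\begin{align*}
(\alpha*_i\alpha')(P)=\sum_{P=P_1X_iP_2}\alpha(P_1)\alpha'(P_2).
\end{align*}

\begin{lem}\label{recursion}
For $a\neq e$, $i\in\{1,2\}$ and every polynomial $P$,
\begin{align}
\tau_a(P)&=\sum_{y,s}c_sd_a(y,s)\,(\tau_y*_{i(s)}\tau_z)(P),\label{rec 1}\\
\tau_e(X_iP)&=(\tau_e*_i\tau_e)(P)+\sum_{a\in T_i}c_a{\sum}'c_sd_a(y,s)\,(\tau_y*_{i(s)}\tau_z)(P).\label{rec 2}
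\end{align}
Moreover, $|\tau_a(P)|\leq4^{\ell}\phi(a)$ for all $a\in H$ and all monomials $P$ of degree $\ell$. In particular, $\|x_i\|\leq4$.
\end{lem}

\begin{proof}
For $P=X_{i_1}\cdots X_{i_\ell}$, the number $\tau_a(P)$ is the sum of $c_{s_1}\cdots c_{s_\ell}$ over all $s_j\in T_{i_j}$ with $s_1\cdots s_\ell=a$. Multiply each term by the sum in (C1), and collect the terms according to $y=s_1\cdots s_{j-1}$ and $s=s_j$. This gives \eqref{rec 1}.

Since $c$ is symmetric, $\tau_e(X_iP)=\sum_{a\in T_i}c_a\tau_a(P)$. Insert \eqref{rec 1}. The term $(y,s)=(e,a)$ of \eqref{rec 1} is $c_a\,\tau_e*_i\tau_e$, and $\sum_{a\in T_i}c_a^2=1$. This gives \eqref{rec 2}.

Let $C_\ell=\sum_{j+j'=\ell-1}C_jC_{j'}$, $C_0=1$, be the Catalan numbers. We show by induction on $\ell$ that $|\tau_a(P)|\leq C_\ell\,\phi(a)$. The case $\ell=0$ is clear. For $a\neq e$, the inductive step follows from \eqref{rec 1} and \eqref{small 1}. For $a=e$, we have $\tau_e(X_i)=0$, and for $\ell\geq2$, \eqref{rec 2} and \eqref{small 2} give
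\begin{align*}
|\tau_e(P)|\leq\left(1+\tfrac1{50}\right)C_{\ell-1}\leq C_\ell .
\end{align*}
Finally, $C_\ell\leq4^\ell$, and $\|x_i\|=\lim_\ell\tau(x_i^{2\ell})^{1/2\ell}$ because $\tau$ is faithful.
\end{proof}

For $\varrho>0$, let $\cP_\varrho$ be the completion of $\CC\langle X_1,X_2\rangle$ in the norm
\begin{align*}
\Big\|\sum_Pf_PP\Big\|_\varrho=\sum_P|f_P|\varrho^{\deg P},
\end{align*}
where $P$ runs over monomials. It is a Banach $*$-algebra with $X_i^*=X_i$. Its elements can be evaluated at any pair of elements of norm at most $\varrho$ in a unital Banach algebra.

The next lemma says that the conditional expectation of every group element onto $W^*(x)$ is an analytic function of $x$.

\begin{lem}\label{analytic}
There are $f_a\in\cP_8$, for $a\in H$, such that
\begin{align*}
\tau(a^{-1}P(x))=\tau(f_a(x)P(x))
\end{align*}
for every polynomial $P$. They can be chosen to depend continuously on the admissible vector $c$.
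\end{lem}

\begin{proof}
In this proof $\|\cdot\|$ denotes the norm of $\cP_8$ or of its dual. For a functional $\alpha$, put $|\alpha|=\sup_P4^{-\deg P}|\alpha(P)|$, with $P$ ranging over monomials. Then $\|\alpha\|\leq|\alpha|$. For $f\in\cP_8$, put $\tau^f(P)=\tau(f(x)P(x))$. By Lemma~\ref{recursion},
\begin{align*}
|\tau_a|\leq\phi(a),\qquad|\tau^f|\leq\|f\|.
\end{align*}
Since $\sum_{j\geq0}4^j8^{-j-1}=\frac14$, we have
\begin{align}\label{star bound}
\|\alpha*_i\alpha'\|\leq\tfrac14\min\{\|\alpha\|\,|\alpha'|,\ |\alpha|\,\|\alpha'\|\}.
\end{align}
For the same reason, the formulas
\begin{align*}
L_iP=\sum_{P=P_1X_iP_2}\tau_e(P_1)P_2,\qquad R_iP=\sum_{P=P_1X_iP_2}P_1\,\tau_e(P_2)
\end{align*}
define operators on $\cP_8$ of norm at most $\frac14$. For $\xi=(\xi_1,\xi_2)\in\cP_8^2$ and $f,g\in\cP_8$, put
\begin{align*}
B_i^\xi(f,g)=g\,\xi_i\,f-g\,(L_if)-(R_ig)\,f.
\end{align*}
This is modeled on Voiculescu's formula for the adjoint of the free difference quotient \cite{Voi98}.

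\medskip
\noindent\textbf{Step 1: a fixed point.}
Let $\mathcal K$ be the set of families $((f_a)_{a\in H},\xi)$ with $f_e=1$, $\|f_a\|\leq\phi(a)$ and $\|\xi_i\|\leq9$. It is complete for the metric
\begin{align*}
\max\Big\{\sup_a\frac{\|f_a-f_a'\|}{\phi(a)},\ \max_i\|\xi_i-\xi_i'\|\Big\}.
\end{align*}
Consider the equations
\begin{align}
f_a&=\sum_{y,s}c_sd_a(y,s)\,B^\xi_{i(s)}(f_y,f_z)\qquad(a\neq e),\label{fix 1}\\
\xi_i&=X_i-\sum_{a\in T_i}c_a{\sum}'c_sd_a(y,s)\,B^\xi_{i(s)}(f_y,f_z).\label{fix 2}
\end{align}
On $\mathcal K$, the element $B_i^\xi(f_y,f_z)$ has norm at most $\frac{19}2\phi(y)\phi(z)$, and it is a Lipschitz function with constant $20\,\phi(y)\phi(z)$. Also $\|X_i\|=8$. By \eqref{small 1} and \eqref{small 2}, the right-hand sides define a map $\mathcal K\to\mathcal K$ with Lipschitz constant at most $\frac25$. Let $((f_a),\xi)$ be its fixed point.

The map depends on $c$ through the coefficients $c_s$ and through $L_i$ and $R_i$. If $x'$ and $L_i'$ correspond to another admissible vector $c'$, then
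\begin{align*}
\|L_i-L_i'\|\leq\sum_{j\geq0}8^{-j-1}\max_{\deg P=j}|\tau(P(x))-\tau(P(x'))|.
\end{align*}
This tends to $0$ as $c'\to c$ by dominated convergence, and the same holds for $R_i$. Together with (C2) and (C3), it follows that the map depends continuously on $c$, uniformly on $\mathcal K$. So the fixed point is continuous in $c$.

\medskip
\noindent\textbf{Step 2: identification of the fixed point.}
Put
\begin{align*}
\Delta_a=\tau^{f_a}-\tau_a,\qquad D_i=\tau^{\xi_i}-\tau_e*_i\tau_e,\qquad
\delta=\max\Big\{\sup_a\frac{\|\Delta_a\|}{\phi(a)},\ \|D_1\|,\ \|D_2\|\Big\}.
\end{align*}
Then $\Delta_e=0$ and $\delta<\infty$. We must show that $\delta=0$.

An occurrence of $X_i$ in a product $fPg$ lies in $f$, in $P$ or in $g$. Using this and the trace property, we get
\begin{align*}
(\tau_e*_i\tau_e)(fPg)=\tau^{g(L_if)}(P)+(\tau^f*_i\tau^g)(P)+\tau^{(R_ig)f}(P),
\end{align*}
first for polynomials and then for $f,g\in\cP_8$ by continuity. Since $\tau^{g\xi_if}(P)=\tau^{\xi_i}(fPg)$, it follows that
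\begin{align*}
\tau^{B_i^\xi(f,g)}(P)=(\tau^f*_i\tau^g)(P)+D_i(fPg).
\end{align*}
Therefore
\begin{align*}
\tau^{B_i^\xi(f_y,f_z)}-\tau_y*_i\tau_z=D_i(f_y\,\cdot\,f_z)+\Delta_y*_i\tau^{f_z}+\tau_y*_i\Delta_z .
\end{align*}
By \eqref{star bound}, this functional has norm at most $\frac32\delta\,\phi(y)\phi(z)$.

Apply $f\mapsto\tau^f$ to \eqref{fix 1} and subtract \eqref{rec 1}. By \eqref{small 1}, we get $\|\Delta_a\|\leq\frac3{100}\delta\,\phi(a)$. In the same way, \eqref{fix 2}, \eqref{rec 2} and \eqref{small 2} give $\|D_i\|\leq\frac3{100}\delta$. Hence $\delta\leq\frac3{100}\delta$, and $\delta=0$.
\end{proof}

\begin{lem}\label{flow}
Let $A$ be a unital $C^*$-algebra with a faithful tracial state $\tau$. Let $t\mapsto x^t=(x_1^t,x_2^t)$ be a $C^1$ path of self-adjoint pairs in $A$, defined on a compact interval, with $\|x_i^t\|\leq4$. Suppose that there is a continuous path $t\mapsto v^t\in\cP_8^2$ such that
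\begin{align}\label{velocity}
\tau(\dot x_i^t\,b)=\tau(v_i^t(x^t)\,b)\qquad\text{for all } b\in C^*(1,x^t).
\end{align}
Then the algebras $C^*(1,x^t)$ are all isomorphic by trace preserving isomorphisms.
\end{lem}

\begin{proof}
Replacing $v_i^t$ by its real part, we may assume that it is self-adjoint. We use the following elementary fact. If $\varrho'<\varrho$ and $f\in\cP_\varrho$, then on pairs of norm at most $\varrho'$ in a unital Banach algebra, $y\mapsto f(y)$ and its first two derivatives are bounded by $C(\varrho,\varrho')\|f\|_\varrho$.

Apply this in the Banach algebra $\cP_6$, with $\varrho'=7$ and $\varrho=8$. By Picard's theorem there is $\varepsilon>0$, independent of $t_0$, such that the equation
\begin{align*}
\partial_t\Phi_{t,t_0}=v^t(\Phi_{t,t_0}),\qquad\Phi_{t_0,t_0}=(X_1,X_2)
\end{align*}
has a solution in $\cP_6^2$ for $|t-t_0|\leq\varepsilon$, with each coordinate within $\frac12$ of its initial value. The solution is self-adjoint. If $y$ is a pair in $A$ of norm at most $6$, then $t\mapsto\Phi_{t,t_0}(y)$ solves $\dot y=v^t(y)$. By uniqueness of solutions,
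\begin{align}\label{flow property}
\Phi_{t_2,t_1}(\Phi_{t_1,t_0}(y))=\Phi_{t_2,t_0}(y)
\end{align}
whenever $y$ has norm at most $4$ and $t_0,t_1,t_2$ lie in an interval of length $\varepsilon$.

Fix $t_0,t_1$ in such an interval and a polynomial $P$, and put $F(t)=\tau(P(\Phi_{t_1,t}(x^t)))$. The series $Q=P(\Phi_{t_1,t+h})$ is bounded in $\cP_6$, uniformly in $h$. By \eqref{flow property},
\begin{align*}
F(t+h)-F(t)=\tau(Q(x^{t+h}))-\tau(Q(\Phi_{t+h,t}(x^t))).
\end{align*}
The two arguments of $Q$ are $x^t+h\dot x^t+o(h)$ and $x^t+hv^t(x^t)+o(h)$. By the trace property, the derivative of $y\mapsto\tau(Q(y))$ at $x^t$ has the form $\dot y\mapsto\sum_i\tau(\dot y_ib_i)$ with $b_i\in C^*(1,x^t)$. So Taylor's formula and \eqref{velocity} give $F(t+h)-F(t)=o(h)$, and $F$ is constant.

Thus the self-adjoint pair $y=\Phi_{t_1,t_0}(x^{t_0})$ has the same joint moments as $x^{t_1}$. Since $\tau$ is faithful, there is a trace preserving isomorphism $C^*(1,x^{t_1})\cong C^*(1,y)$. By \eqref{flow property}, $x^{t_0}=\Phi_{t_0,t_1}(y)$, so $C^*(1,y)=C^*(1,x^{t_0})$. Finitely many such steps cover the whole interval.
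\end{proof}

\subsection{Combinatorial ingredient}

We take for $\phi$ the two-point function of the Ising model on the Cayley graph. On a finite graph with couplings $J_\epsilon\geq0$, the Ising measure gives a configuration $\sigma\in\{\pm1\}^V$ a probability proportional to $\exp\big(\sum_{\epsilon=\{y,y'\}}J_\epsilon\sigma_y\sigma_{y'}\big)$. We write $\langle\cdot\rangle$ for its expectation and $p_\epsilon=\tanh J_\epsilon$.

We use Griffiths' inequalities \cite[Chapter~3]{FV17}. They state that if $U$ and $U'$ are products of spins, then $\langle U\rangle\geq0$ and $\langle UU'\rangle\geq\langle U\rangle\langle U'\rangle$. In particular, $\langle U\rangle$ is nondecreasing in each coupling.

\begin{lem}\label{ising}
Consider a finite graph with $p_\epsilon=p\in(0,1)$ for every edge, and distinct vertices $o,a$. There are weights $0\leq w(\gamma)\leq p^{|\gamma|}$ on the trails $\gamma$ from $o$ to $a$ such that $\sum_\gamma w(\gamma)=\langle\sigma_o\sigma_a\rangle$ and, for every edge $\epsilon=\{y,y'\}$,
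\begin{align*}
p\,\big|\langle\sigma_o\sigma_y\rangle\langle\sigma_{y'}\sigma_a\rangle-\langle\sigma_o\sigma_{y'}\rangle\langle\sigma_y\sigma_a\rangle\big|\leq\sum_{\gamma\ni\epsilon}w(\gamma).
\end{align*}
\end{lem}

\begin{proof}
We treat the $p_\epsilon$ as independent variables and set them equal to $p$ at the end.

Let $\tilde\sigma$ be an independent copy of $\sigma$, and put $\theta_v=\sigma_v\tilde\sigma_v$. Given $\theta$, the law of $\sigma$ is an Ising measure with the nonnegative couplings $J_{\{v,v'\}}(1+\theta_v\theta_{v'})$. Hence both of the variables
\begin{align*}
(\sigma_o\sigma_a-\tilde\sigma_o\tilde\sigma_a)&(\sigma_y\sigma_{y'}-\tilde\sigma_y\tilde\sigma_{y'})(1\pm\theta_o\theta_y)\\
&=\sigma_o\sigma_a\sigma_y\sigma_{y'}(1-\theta_o\theta_a)(1-\theta_y\theta_{y'})(1\pm\theta_o\theta_y)
\end{align*}
have nonnegative expectation. Expanding the left-hand side gives
\begin{align}\label{ginibre}
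\big|\langle\sigma_o\sigma_y\rangle\langle\sigma_{y'}\sigma_a\rangle-\langle\sigma_o\sigma_{y'}\rangle\langle\sigma_y\sigma_a\rangle\big|
&\leq\langle\sigma_o\sigma_a\sigma_y\sigma_{y'}\rangle-\langle\sigma_o\sigma_a\rangle\langle\sigma_y\sigma_{y'}\rangle\nonumber\\
&=(1-p_\epsilon^2)\frac{\partial}{\partial p_\epsilon}\langle\sigma_o\sigma_a\rangle .
\end{align}

Let $E$ be the edge set, and write $p^F=\prod_{\epsilon'\in F}p_{\epsilon'}$. For $E'\subseteq E$, let $Z(E')$ be the sum of $p^F$ over the sets $F\subseteq E'$ in which every vertex has even degree. Expanding $e^{J\sigma_v\sigma_{v'}}=\cosh J\,(1+\sigma_v\sigma_{v'}\tanh J)$ gives
\begin{align*}
\langle\sigma_o\sigma_a\rangle=\frac1{Z(E)}\sum_Fp^F,
\end{align*}
where $F$ runs over the subsets of $E$ whose vertices of odd degree are exactly $o$ and $a$.

Fix an order on $E$, and explore such an $F$ starting from $o$. At the current vertex, examine the unexamined edges in order until one in $F$ is found, and traverse it. Stop on reaching $a$. By parity, the exploration cannot get stuck earlier, so it produces a trail $\gamma$. The set $\bar\gamma$ of examined edges depends only on $\gamma$, and the sets producing this trail are exactly those with $F\cap\bar\gamma=\gamma$. Hence $\langle\sigma_o\sigma_a\rangle=\sum_\gamma w(\gamma)$, where
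\begin{align*}
w(\gamma)=p^\gamma\,\frac{Z(E\setminus\bar\gamma)}{Z(E)}\leq p^\gamma
\end{align*}
if $\gamma$ can be produced, and $w(\gamma)=0$ otherwise.

If $\epsilon\in E'$, then $Z(E')=Z(E'\setminus\{\epsilon\})(1+p_\epsilon b)$, where $b$ is the value of $\langle\sigma_y\sigma_{y'}\rangle$ for the edge set $E'\setminus\{\epsilon\}$. So $\partial_{p_\epsilon}\log Z(E')=b/(1+p_\epsilon b)$. By Griffiths' inequalities, this is nonnegative and nondecreasing in $E'$. If $\epsilon\notin E'$, the derivative is $0$. Therefore $Z(E\setminus\bar\gamma)/Z(E)$ is nonincreasing in $p_\epsilon$, and
\begin{align*}
p_\epsilon\frac{\partial}{\partial p_\epsilon}\langle\sigma_o\sigma_a\rangle\leq\sum_{\gamma\ni\epsilon}w(\gamma).
\end{align*}
Together with \eqref{ginibre}, this proves the lemma.
\end{proof}

\begin{lem}\label{existence of cuts}
Let $k\geq2$ and $0<\beta<\frac12-\frac1{2k}$, and let $N$ be sufficiently large in terms of $k$ and $\beta$. Suppose that the Cayley graph of $(H,T)$ has no cycle of length at most $k$, and that for every $\ell\geq1$ it has at most $(2N^\beta)^\ell$ trails of length $\ell$ between any two vertices. Then there is a system of cuts.
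\end{lem}

\begin{proof}
Put
\begin{align*}
p=300k^2N^{-1/2},\qquad r=2N^\beta p,\qquad\eta=(4r)^k/p.
\end{align*}
All three tend to $0$ as $N\to\infty$, by the assumption on $\beta$. Take $N$ so large that $p\leq\frac13$, $r\leq\frac14$ and $3k\eta+p^{2/k}\leq\frac1{100}$. Then $4r\leq p^{1/k}$. For any two vertices and any $j\geq1$, the trails $\gamma$ between them satisfy
\begin{align}\label{tail}
\sum_{|\gamma|\geq j}|\gamma|\,p^{|\gamma|}\leq\sum_{\ell\geq j}(2r)^\ell\leq(4r)^j.
\end{align}

Consider the Ising model with $p_\epsilon=p$ on finite subgraphs exhausting the Cayley graph. By monotonicity, $\langle\sigma_y\sigma_{y'}\rangle$ has a limit that is independent of the exhaustion. The limit is therefore of the form $\phi(y^{-1}y')$, with $\phi(e)=1$. Griffiths' inequalities give $\phi(bb')\geq\phi(b)\phi(b')$ and $\phi(s)\geq p$ for $s\in T$. With Lemma~\ref{ising} and \eqref{tail}, we get
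\begin{align}\label{two sided}
p^{|a|}\leq\phi(a)\leq p^{|a|/k},
\end{align}
where $|a|$ is the word length.

Fix $a\neq e$, and define
\begin{align*}
h(y)=\log\frac{\phi(y)}{\phi(y^{-1}a)},\qquad d_a(y,s)=\frac{h(y)-h(ys)}{h(e)-h(a)}.
\end{align*}
By \eqref{two sided}, the denominator is $2\log(1/\phi(a))\geq\frac{2|a|}k\log(1/p)>0$. Condition (C1) holds because the sum telescopes.

For an edge $\epsilon=\{y,ys\}$, put
\begin{align*}
u=\phi(y)\phi(z),\qquad u'=\phi(ys)\phi(y^{-1}a),\qquad W_\epsilon=|u-u'|.
\end{align*}
The number $W_\epsilon$ does not depend on the orientation of the edge. We have $h(y)-h(ys)=\log(u/u')$ and $p^2\leq u/u'\leq p^{-2}$. Since $t\log t\leq(t-1)(1+\log t)$ for $t\geq1$,
\begin{align*}
u\,|\log(u/u')|\leq(1+2\log(1/p))\,W_\epsilon\leq3\log(1/p)\,W_\epsilon .
\end{align*}
Hence
\begin{align}\label{edge bound}
|d_a(y,s)|\,\phi(y)\phi(z)\leq\frac{3k}{2|a|}W_\epsilon .
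\end{align}

On a finite subgraph, the weights of Lemma~\ref{ising} for $o=e$ satisfy
\begin{align*}
\sum_\gamma|\gamma|\,w(\gamma)\leq k|a|\,\phi(a)+(4r)^{k|a|}\leq2k|a|\,\phi(a),
\end{align*}
by \eqref{tail} and \eqref{two sided}. Sum the inequality of Lemma~\ref{ising} over all edges and apply Fatou's lemma. This gives $p\sum_\epsilon W_\epsilon\leq2k|a|\,\phi(a)$. Each edge has two orientations, so \eqref{edge bound} yields
\begin{align*}
\sum_{y,s}|d_a(y,s)|\,\phi(y)\phi(z)\leq\frac{6k^2}p\,\phi(a)=\frac{N^{1/2}}{50}\,\phi(a).
\end{align*}
This is (C2).

Now let $a\in T$. There is no cycle of length at most $k$, so every trail from $e$ to $a$ other than the single edge $\{e,a\}$ has length at least $k$. The same argument therefore gives
\begin{align*}
p\sum_{\epsilon\neq\{e,a\}}W_\epsilon\leq(4r)^k=\eta p.
\end{align*}
By \eqref{edge bound}, these edges contribute at most $3k\eta$ to the sum in (C3). The only remaining term is $(y,s)=(a,a^{-1})$, which contributes $\phi(a)^2\leq p^{2/k}$. This proves (C3).
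\end{proof}

\subsection{Proof of Theorem~\ref{main 1}}

Let $H=G*\FF_N$, and let $g_1',\dots,g_N'$ be a basis of $\FF_N$. Let $T_1$ consist of the elements $g_j^{\pm1}$ and $g_j'^{\pm1}$ with $j\leq N/2$, and let $T_2$ consist of those with $j>N/2$. Then $|T_i|=2N$.

In the Cayley graph of $H$, every edge labeled by some $g_j'$ is a bridge. So there is no cycle of length at most $k$. A trail between two given vertices crosses exactly the bridges that separate them, say $b$ of them, in a prescribed order. The rest of it consists of $b+1$ possibly empty trails with prescribed endpoints, each in a copy of the Cayley graph of $G$. If the total length is $\ell$, there are $\binom\ell b\leq2^\ell$ ways to choose their lengths. Hence there are at most $(2N^\beta)^\ell$ such trails. For large $N$, Lemma~\ref{existence of cuts} provides a system of cuts.

Let $x_1',x_2'\in\CC\FF_N$ be defined like $x_1,x_2$, with $g_j'$ in place of $g_j$. For $0\leq t\leq\pi/2$, put
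\begin{align*}
x_i^t=(\cos t)\,x_i+(\sin t)\,x_i'=\sum_{s\in T_i}c_s(t)\,s.
\end{align*}
Each vector $c(t)$ is admissible, so $\|x_i^t\|\leq4$ by Lemma~\ref{recursion}. Let $f_a^t$ be given by Lemma~\ref{analytic}. Then
\begin{align*}
v_i^t=\sum_{s\in T_i}\dot c_s(t)\,f^t_{s^{-1}}
\end{align*}
is a continuous path in $\cP_8$ satisfying \eqref{velocity}. By Lemma~\ref{flow}, there is a trace preserving isomorphism
\begin{align*}
C^*(1,x_1,x_2)\cong C^*(1,x_1',x_2').
\end{align*}

The elements $x_1'$ and $x_2'$ are freely independent. The distribution of each is a rescaled Kesten measure \cite{Kes59}, which has no atoms and whose support is an interval. So a homeomorphism of intervals carries it to the semicircle law. It follows that $C^*(1,x_1',x_2')$ is generated by two free semicircular elements, that is, it is isomorphic to $\cS$.

Finally, let $E$ be the trace preserving conditional expectation from $L(G)$ onto $W^*(1,x_1,x_2)$. By Lemma~\ref{analytic}, $E(a^{-1})=f_a^0(x_1,x_2)$ belongs to $C^*(1,x_1,x_2)$ for every $a\in G$. So $E$ maps $C^*_r(G)$ onto $C^*(1,x_1,x_2)$.
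\qed

\section{Free Burnside groups}

In this section we prove Theorem~\ref{main 2}. We need two facts about Burnside groups. The first is the presentation on which Adian's proof of nonamenability rests.

\begin{thm}[\cite{Adi82}]\label{Adian}
Let $N\geq2$ and let $n\geq665$ be odd. Then $B(N,n)$ has a presentation $\langle g_1,\dots,g_N\mid\mathcal R\rangle$ on its free generators with the following properties.
\begin{enumerate}[i)]
\item Dehn's condition holds with rate $\frac13$. That is, every nonempty cyclically reduced word representing $e$ has a cyclic shift containing a subword $U$ such that, for some word $V$, the word $UV$ is a cyclic shift of an element of $\mathcal R^{\pm1}$ and $|U|-|V|\geq\frac13|UV|$.
\item For every $\ell$, the set $\mathcal R$ contains at most $(2N-1)^{\ell/45}$ words of length $\ell$.
\end{enumerate}
\end{thm}

The second is the following embedding theorem.

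\begin{thm}[\cite{Shi76}]\label{embedding}
For odd $n\geq665$, the group $B(2,n)$ contains $B(\infty,n)$.
\end{thm}

\begin{lem}\label{Burnside sparse}
There is $N_1$ such that, for all $N\geq N_1$ and all odd $n\geq665$, the free generators of $B(N,n)$ are $(\frac15,2)$-sparse.
\end{lem}

\begin{proof}
The $2N$ elements $g_j^{\pm1}$ are distinct, as one sees in the abelianization.

Let $W$ be a word of length $L$ representing $e$. Reduce it cyclically, replace a subword $U$ as in Theorem~\ref{Adian} by $V^{-1}$, and repeat. Each replacement shortens the word by at least one third of the length of the relator used. So $W$ is freely equal to a product of conjugates of relators whose lengths add up to at most $3L$. By van Kampen's lemma \cite[Chapter~V]{LS77}, there is a planar diagram with boundary label $W$ whose faces have total perimeter at most $3L$. Such a diagram has at most $2L$ edges.

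Fix vertices $y$ and $z$, and a geodesic $\gamma_0$ from $z$ to $y$. Let $\gamma$ be a trail of length $\ell$ from $y$ to $z$. Then $\gamma\gamma_0$ is a closed path of length $L=\ell+|\gamma_0|\leq2\ell$. Choose a diagram for it as above, rooted at the first edge of $\gamma$.

We claim that $\gamma$ is determined by the underlying rooted planar map and the labels of its faces. Indeed, an edge of $\gamma$ that lies on a face gets its label from that face. Any other edge of $\gamma$ is traversed twice by the boundary of the diagram. The two traversals map to the same edge of the Cayley graph, and $\gamma$ is a trail, so the other traversal belongs to $\gamma_0$. Its label is therefore known.

There are at most $12^q$ rooted planar maps with $q$ edges \cite{Tut63}, so there are at most $2\cdot144^L$ possible maps. A face of perimeter $j$ has at most $2j(2N-1)^{j/45}\leq2^j(2N-1)^{j/45}$ possible labels. So there are at most $8^L(2N-1)^{L/15}$ labelings of the faces. Since $L\leq2\ell$, the number of trails is at most
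\begin{align*}
\big(2\cdot1152^2\,(2N)^{2/15}\big)^\ell .
\end{align*}
As $\frac2{15}<\frac15$, this is at most $N^{\ell/5}$ once $N$ exceeds an absolute constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main 2}]
Take $k=2$ and $\beta=\frac15<\frac14$, and choose an even $N\geq\max\{N_0,N_1\}$. By Lemma~\ref{Burnside sparse} and Theorem~\ref{main 1}, two self-adjoint elements of $\CC[B(N,n)]$ generate a copy of $\cS$ with a trace preserving conditional expectation.

By Theorem~\ref{embedding}, $B(N,n)\leq B(2,n)\leq B(m,n)$. The reduced $C^*$-algebra of a subgroup is the range of a trace preserving conditional expectation, so the same conclusion holds in $C^*_r(B(m,n))$. The two embeddings follow from $C^*_r(\FF_2)\subseteq\cS$, since trace preserving embeddings extend to the weak closures.
\end{proof}

\begin{rmk}
The constants in Theorem~\ref{Adian} enter only through their quotient $\frac1{45}/\frac13=\frac1{15}$. The same proof applies to any family of Dehn presentations with a fixed rate, on sufficiently many generators, for which this quotient is a constant smaller than $\frac18$.
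\end{rmk}

\section{Subgroups and the local lifting property}

We close with two consequences. The first is an operator algebraic Tits alternative for Burnside groups.

\begin{cor}
Let $n\geq1003$ be odd, and let $G$ be a subgroup of $B(m,n)$. Then either $G$ is finite cyclic, or $C^*_r(G)$ contains $C^*_r(\FF_2)$ and $L(G)$ contains $L(\FF_2)$.
\end{cor}

\begin{proof}
By a theorem of Atabekyan \cite{Ata09}, for these exponents every noncyclic subgroup of $B(m,n)$ contains $B(\infty,n)$. Apply Theorem~\ref{main 2}.
\end{proof}

The second uses the conditional expectation. It requires no approximation property of the Burnside group itself.

\begin{cor}
For $m\geq2$ and odd $n\geq665$, the algebra $C^*_r(B(m,n))$ does not have the local lifting property.
\end{cor}

\begin{proof}
The local lifting property passes to the range of a conditional expectation, so otherwise $\cS$ would have it. The trace of $\cS$ is Connes embeddable, and on a $C^*$-algebra with the local lifting property every such trace is amenable \cite[Chapter~6]{BO08}. Its restriction to $C^*_r(\FF_2)\subseteq\cS$ would then be amenable, contradicting the nonamenability of $\FF_2$.
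\end{proof}

\end{document}
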